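\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\HS}{\operatorname{HS}}
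\newcommand{\op}{\operatorname{op}}

\title{Dense lattice packings with affine symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that in every sufficiently large dimension $N$, some lattice packs
spheres with density at least $N^{2+c/(\log\log N)^3}\,2^{-N}$, where $c>0$ is
absolute. The previous record was of order $N^2\log\log N\,2^{-N}$. The
improvement exceeds every power of $\log N$, and so disproves a conjecture of
Venkatesh. The lattices are invariant under a product of affine groups over
prime fields.
\end{abstract}

\paragraph*{Statement on AI use.}
The arguments and text of this paper were produced by an AI model. They have
not been refereed.

\section{Introduction}

Write $\Delta_N^{\rm lat}$ for the largest fraction of $\R^N$ that can be
filled by nonoverlapping balls of equal radius centered at the points of a
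lattice.

The classical estimate $2^N\Delta_N^{\rm lat}\ge2$ is due to Minkowski and
Hlawka~\cite{Hlawka}. Rogers~\cite{Rogers} raised the right side to $cN$, and
Venkatesh~\cite{Venkatesh} reached $cN\log\log N$ for infinitely many $N$ by
imposing cyclotomic symmetry. Campos, Jenssen, Michelen, and
Sahasrabudhe~\cite{CJMS} obtained the order $N\log N$ for packings that need
not be lattices. Klartag~\cite{Klartag} then proved
$2^N\Delta_N^{\rm lat}\ge cN^2$ by deforming an ellipsoid at random; see
Rezvyakova~\cite{Rezvyakova} for the constant. Abuya, Gargava, and
Zhao~\cite{AGZ} made this deformation respect Venkatesh's symmetries and
obtained $cN^2\log\log N$ for infinitely many $N$. Most recently, Gargava,
Gr\"obner, and Simkin~\cite{GGS} extended that bound to all large $N$. To our
knowledge, no better order of magnitude was known, even for nonlattice
packings.

\begin{theorem}\label{thm:main}
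There is an absolute constant $c>0$ such that every sufficiently large integer
$N$ satisfies
\[
 \Delta_N^{\rm lat}\ge N^2\exp\left(\frac{c\log N}{(\log\log N)^3}\right)2^{-N}.
\]
\end{theorem}

A conjecture of Venkatesh, recorded in~\cite[Section~1]{AGZ}, asserts that
$2^N\Delta_N^{\rm lat}\le N^2(\log N)^{O(1)}$. Theorem~\ref{thm:main} refutes
it. The weaker assertion $2^N\Delta_N^{\rm lat}\le N^{2+o(1)}$ is not affected,
and the known upper bounds, such as that of Kabatiansky and
Levenshtein~\cite{KL}, remain exponentially far away.

We first describe informally where the gain comes from. Suppose that a finite
group $G$ acts on a lattice of covolume one, with character $\chi$. The
invariant quadratic forms make up a space of dimension about
$\sum_g\chi(g)^2/(2|G|)$, and a free orbit of lattice points puts a single
constraint on such a form. The mechanism of~\cite{Klartag,AGZ} should therefore
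yield a lattice-free ellipsoid of volume about $\Gamma N^2$, where
$\Gamma=\sum_g(\chi(g)/N)^2$. For the $m$th roots of unity acting on a
cyclotomic module, $\Gamma=m/\varphi(m)=O(\log\log N)$.

We use instead a subgroup of bounded index in the affine group of $\F_p$. It
has order $\asymp p^2$, and most of its elements fix one point of $\F_p$. Take
its regular permutation representation, and add copies of $\F_p$ until they
account for a fraction $\theta$ of the coordinates. Then
$\Gamma\ge1+c\theta^2$. This factor multiplies under products. We will take
$\theta\asymp1/\log\log N$ and use $\asymp\log N/\log\log N$ primes.

The difficulty is that these actions are far from free. Each right ideal of
$\Q G$ cuts out a sublattice, and if one of these infinitely many sublattices
is too dense, it contributes unwanted short vectors. Most of the paper is
spent bounding their determinants from below. For the regular representation,
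the required bound, without a margin, is Hadamard's inequality. We show in
Proposition~\ref{prop:structure} that it is nearly sharp only when the ideal
nearly comes from a subgroup, with a linear error estimate. In all other cases
there is enough room to pay for the copies of $\F_p$.

The letters $c$ and $C$ stand for positive absolute constants, not necessarily
the same at each occurrence. The constants implied by $O(\cdot)$ and $\asymp$
are also absolute. We write $B_N$ for the open unit ball, and interpret
$x\log(y/x)$ as $0$ when $x=0$.

\begin{remark}[Relation to earlier methods]
The closest predecessor is~\cite{GGS}, which treats cyclic groups acting on
several glued cyclotomic components. Condition~\eqref{eq:stable} below is a
noncommutative version of the condition on the support exponent there.
Rescaling the components, and padding with fixed coordinates to reach every
dimension, also appear in~\cite{GGS}. Nonfree permutation actions were used
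earlier by Gaborit and Z\'emor~\cite{GZ}, and like~\cite{GZ,Moustrou,GS} we
obtain random invariant lattices from codes. Gaining volume from the concavity
of $\log\det$ is Klartag's idea, and using a large multiplicity to control the
variance in each direction comes from~\cite{AGZ}. Since we can afford
logarithmic losses, we replace Klartag's process by one Gaussian step and
\v{S}id\'ak's inequality, in the manner of the vector-balancing arguments of
Gluskin~\cite{Gluskin} and Giannopoulos~\cite{Giannopoulos}.
\end{remark}

\section{Permutation lattices}\label{sec:setup}

\subsection{Heights and a packing criterion}

Let $X$ be a finite set, and give $\R^X$ its standard inner product. The
\emph{height} $h(W)$ of a subspace $W\subset\Q^X$ is the logarithm of the Gram
determinant of a basis of $W\cap\Z^X$, with $h(0)=0$. Thus $e^{h(W)}$ is a
positive integer. We use the standard relations
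\begin{equation}
 h(W^\perp)=h(W),\qquad h(W+W')+h(W\cap W')\le h(W)+h(W');
\label{eq:height-facts}
\end{equation}
see~\cite[Chapter~I]{Schmidt} and~\cite{Grayson}. For a positive-definite
operator $S$, define $h_S(W)$ in the same way using the inner product
$\langle Sx,y\rangle$. We also put
\[
 \dist(W,W')=\dim(W+W')-\dim(W\cap W').
\]

Let a finite group $G$ act on a set $\Omega$ of size $n$, and let $\fix(g)$ be
the number of points fixed by $g$. Define
\[
 \Gamma(\Omega)=\sum_{g\in G}\left(\frac{\fix(g)}n\right)^2.
\]
Every right ideal of $\Q G$ has the form $I=e\Q G$ for a self-adjoint
idempotent $e$, and determines the subspace $I\Q^\Omega=e\Q^\Omega$. This
subspace is preserved by all $G$-equivariant endomorphisms of $\Q^\Omega$. Its
orthogonal complement corresponds to the right ideal $I^\perp=(1-e)\Q G$.

We call $\Omega$ \emph{stable} if it contains a free orbit and there is a
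self-adjoint operator $S$ on $\R^\Omega$, commuting with $G$, with determinant
one and eigenvalues in $[1/n,n]$, such that
\begin{equation}
 h_S(I\Q^\Omega)\ge k\log\frac nk+\frac1n,\qquad k=\dim I\Q^\Omega,
\label{eq:stable}
\end{equation}
for every right ideal $I$ other than $0$ and $\Q G$.

\begin{theorem}[Packing criterion]\label{thm:criterion}
Let $\Omega$ be a stable $G$-set of sufficiently large size $n$. If
$n^{20}\le N\le n^{50}$, then
\[
 \Delta_N^{\rm lat}\ge c\,\Gamma(\Omega)\frac{N^2}{(\log N)^4}\,2^{-N}.
\]
\end{theorem}

\subsection{Products of affine groups}

Let $t$ be a large integer, and set
\[
 P=t^{30},\qquad j=2^{60},\qquad s=P/\sqrt j.
\]

\begin{lemma}[Choice of primes]\label{lem:primes}
There are primes $p_i=j\ell_i+1\in(P/2,P]$, for $1\le i\le t$, such that the
integers $\ell_i$ are pairwise coprime and have no prime factor below $t^3$.
\end{lemma}

\begin{proof}
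Consider the odd $\ell$ for which $j\ell+1$ is a prime in $(P/2,P]$. There are
$\asymp P/\log P$ of them. By the Bombieri--Vinogradov theorem, this sequence
has level of distribution $P^{1/3}$, with density $1/\varphi(d)$ for
divisibility by an odd squarefree $d$. The linear
sieve~\cite[Chapter~8]{HR} gives a lower bound of the expected order when the
level is a fixed power greater than $2$ of the sifting limit. Sifting by the
odd primes below $t^3=P^{1/10}$ therefore leaves at least $cP/(\log P)^2$
values of $\ell$. Each has at most ten prime factors, so it shares a factor
with at most $10P/t^3$ of these values. A greedy choice gives
$ct^3/(\log P)^2\ge t$ pairwise coprime ones.
\end{proof}

Let $G_i$ be the group of maps $x\mapsto\alpha x+\beta$ of $\F_{p_i}$ with
$\alpha^{\ell_i}=1$. Write $T_i$ for its normal subgroup of translations and
$H_i$ for the stabilizer of $0$. The orders $|G_i|=p_i\ell_i$ are odd and
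pairwise coprime. Put
\[
 b_i=\left\lfloor\frac{c_0\ell_i}{\log P}\right\rfloor,\qquad
 \theta_i=\frac{b_i}{\ell_i+b_i}\asymp\frac1{\log P},
\]
where the absolute constant $c_0\in(0,1)$ will be fixed in
Proposition~\ref{prop:product}. Let $X_i$ be the disjoint union of $G_i$,
acted on by left multiplication, and $b_i$ copies of $\F_{p_i}$. Set
\[
 G=G_1\times\dots\times G_t,\qquad X=X_1\times\dots\times X_t.
\]
Finally, let $\Omega$ consist of $|G|$ copies of $X$ and $|X|$ copies of $G$.
Its size $n=2|G||X|$ satisfies $P^{2t}\le n\le P^{4t}$.

Let $e_i\in\Q G$ be the average of the elements of $T_i$. It is a central
idempotent. Since $T_i$ acts freely on $\Omega$, its trace on $\R^\Omega$ is
$n/p_i$. Hence the operator
\[
 S=\prod_{i=1}^t s^{-1/p_i}\bigl(\Id+(s-1)e_i\bigr)
\]
commutes with $G$, has determinant one, and has eigenvalues in $[1/n,n]$. If
$W$ is preserved by every $e_i$, then
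\begin{equation}
 h_S(W)=h(W)+\bigl(a(W)-\varpi\dim W\bigr)\log s,
 \qquad a(W)=\sum_i\dim e_iW,\quad \varpi=\sum_i\frac1{p_i}.
\label{eq:rescale}
\end{equation}

Our principal technical result is the following.

\begin{theorem}[Height inequality]\label{thm:stable}
If $t$ is sufficiently large, then $S$ satisfies~\eqref{eq:stable}. In
particular, $\Omega$ is stable.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $t=\lfloor\log N/(2400\log\log N)\rfloor$. Then
\[
 N^{1/40-o(1)}=P^{2t}\le n\le P^{4t}\le N^{1/20},
\]
so Theorems~\ref{thm:stable} and~\ref{thm:criterion} apply for large $N$. Each
of the $p_i(\ell_i-1)$ elements of $G_i\setminus T_i$ fixes $b_i$ points of
$X_i$, which is a proportion $\theta_i/p_i$. Half of $\Omega$ consists of
copies of $X$, and therefore
\[
 \Gamma(\Omega)\ge\frac14\prod_{i=1}^t
 \left(1+\frac{\ell_i-1}{p_i}\theta_i^2\right)
 \ge\exp\left(\frac{ct}{(\log P)^2}\right)
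 \ge\exp\left(\frac{c\log N}{(\log\log N)^3}\right).
\]
Decreasing $c$ absorbs the constant and the factor $(\log N)^{-4}$ in
Theorem~\ref{thm:criterion}.
\end{proof}

Sections~\ref{sec:invariant} and~\ref{sec:verify} prove
Theorem~\ref{thm:stable}. Sections~\ref{sec:average} and~\ref{sec:select}
prove Theorem~\ref{thm:criterion} and can be read independently of them.

\section{Heights of translation-invariant subspaces}\label{sec:invariant}

\subsection{Exposing one coordinate at a time}

Let $U=\Q^m$, let $X$ be any finite set, and let $W\subset U^X$ be a space of
$U$-valued functions. Heights refer to the standard integer lattices. For
$Z\subset X$, write $W(Z)$ for the functions in $W$ that vanish on $Z$, and
$W_Z$ for those supported on $Z$. Put $\rk(Z)=\dim W-\dim W(Z)$. Define
positive-semidefinite operators $A_x$ on $W\otimes\R$ by
$\langle A_xF,F\rangle=|F(x)|^2$, so that $\sum_xA_x=\Id$.

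Let $E(x|Z)$ be the real orthogonal complement of $W(Z\cup\{x\})$ in $W(Z)$.
Denote its dimension by $k(x|Z)$, and the determinant of the compression of
$A_x$ to it by $\delta(x|Z)>0$. The space
\[
 U(x|Z)=\{F(x):F\in W(Z)\}\subset U
\]
also has dimension $k(x|Z)$. In particular, $k(x|Z)$ is nonincreasing in $Z$.
Once an ordering of $X$ is given, we write $k_x,\delta_x,U_x$ for these objects
when $Z$ is the set of predecessors of $x$.

\begin{lemma}[Chain rule]\label{lem:chain}
For every ordering of $X$, we have $\sum_xk_x=\dim W$ and
\[
 h(W)\ge\sum_x\bigl(h(U_x)-\log\delta_x\bigr),\qquad
 \log\delta_x\le k_x\log\frac{\Tr A_x}{k_x}.
\]
\end{lemma}

\begin{proof}
Filter the lattice of $W$ by the spaces $W(Z)$, with $Z$ an initial segment.
Its Gram determinant is the product of those of the successive quotients,
realized in the spaces $E(x|Z)$. Evaluation at $x$ multiplies the Gram
determinant of the corresponding quotient by $\delta_x$, and maps that quotient
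onto a finite-index subgroup of $U_x\cap\Z^m$. This gives the first inequality.
The second is AM--GM.
\end{proof}

When $m=1$, the number $\Tr A_x\le1$ is the diagonal entry $\Pi(x,x)$ of the
orthogonal projection onto $W$. If the evaluations at the points of $Z$ are
linearly independent on $W$, then listing $Z$ first gives the Hadamard bound
\begin{equation}
 h(W)\ge\sum_{x\in Z}\log\frac1{\Pi(x,x)}.
\label{eq:hadamard}
\end{equation}

\subsection{Slack and near equality}

In this subsection $G$ is an arbitrary finite group, and $J\subset U^G$ is a
nonzero subspace invariant under right translations. We apply the preceding
notation to $J$, and set $k=\dim J$ and $u=k/|G|$. By symmetry, $\Tr A_x=u$ for
every $x$. Define the \emph{cost} of exposing $x$ after $Z$ by
\[
 \xi(x|Z)=k(x|Z)\log\frac u{k(x|Z)}-\log\delta(x|Z).
\]
The \emph{slack} $\Sigma=\Sigma(J)$ is the largest total cost of an ordering of
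$G$.

Let $\Pi_Z$ be the projection of $J\otimes\R$ onto the orthogonal complement of
$J(Z)$, and put
\[
 f_Z(y)=\Tr(A_y\Pi_Z)/u\in[0,1].
\]
This is nondecreasing in $Z$, equals $1$ for $y\in Z$, and satisfies
$u\sum_yf_Z(y)=\rk(Z)$. Since $A_x$ kills $J(Z\cup\{x\})$, its compression to
$E(x|Z)$ has trace $u(1-f_Z(x))$. By AM--GM and $-\log(1-f)\ge f$,
\begin{equation}
 \xi(x|Z)\ge k(x|Z)f_Z(x)\ge0.
\label{eq:cost}
\end{equation}

\begin{lemma}[Consequences of small cost]\label{lem:cost}
For all $Z\subset G$ and $x\in G$,
\begin{itemize}
\item[(i)] $u\sum_yf_Z(y)(1-f_Z(y))\le2\Sigma$;
\item[(ii)] $\Tr\bigl((\Id-\Pi_{\{x\}})(\Pi_{Z\cup\{x\}}-\Pi_Z)\bigr)\le\xi(x|Z)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) In a uniformly random ordering, $\E k_y=u$ by symmetry. Now move $Z$ to the
front. Let $z_y$ be the new value of $\E k_y$ for $y\notin Z$, and let $z_y=0$
for $y\in Z$. Writing $f_y=f_Z(y)$, we have $0\le z_y\le u$ and
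$\sum z_y=k-\rk(Z)=u\sum(1-f_y)$. This identity and~\eqref{eq:cost} give
\[
 \sum_y(u-z_y)(1-f_y)=\sum_yz_yf_y\le\Sigma.
\]
Now use $uf_y(1-f_y)\le z_yf_y+(u-z_y)(1-f_y)$.

(ii) Take an orthonormal eigenbasis $(v_a)$ for the compression of $A_x$ to
$E(x|Z)$, with eigenvalues $\lambda_a>0$. The vectors
$\lambda_a^{-1/2}A_x^{1/2}v_a$ are orthonormal, so the numbers
$\nu_a=|A_xv_a|^2/\lambda_a$ have sum at most $\Tr A_x=u$. Since $A_xv_a$ lies
in the range of $\Pi_{\{x\}}$, Cauchy--Schwarz gives
$|\Pi_{\{x\}}v_a|^2\ge\lambda_a/\nu_a$. The trace in question is thus at most
\[
 \sum_a(1-\lambda_a/\nu_a)\le\sum_a\log(\nu_a/\lambda_a)\le\xi(x|Z),
\]
where the last step is AM--GM for the $\nu_a$.
\end{proof}

For a subgroup $K\le G$, call a subspace $V\subset U^G$ \emph{$K$-split} if it
is the direct sum of the spaces $V_{Kx}$ over the right cosets $Kx$.

\begin{proposition}[Structure of near equality]\label{prop:structure}
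There are a subgroup $K\le G$ and a right-invariant $K$-split subspace
$J^*\subset U^G$ such that
\[
 \dist(J,J^*)\le C\Sigma\qquad\text{and}\qquad [G:K]\,\kappa\le C\Sigma,
\]
where $\kappa=\dim\{F\in J^*_K:F(1)=0\}$. The constant does not depend on $G$
or $m$.
\end{proposition}

\begin{proof}
\emph{Step 1: the subgroup.} Call $Z$ closed if $f_Z(y)\le1/8$ for all
$y\notin Z$. Intersections and right translates of closed sets are closed. Let
$K$ be the smallest closed set containing $1$. For $x\in K$, the smallest
closed set containing $x$ is $Kx$, so $Kx\subset K$. Hence $K$ is a subgroup.

Starting from $Z=\{1\}$, repeatedly add a point $y$ with $f_Z(y)>1/8$. This
never leaves $K$ and stops only at a closed set, so it gives an ordering of
$K$. Fix a set $\mathcal R$ of right coset representatives, and order each
$Kx$, $x\in\mathcal R$, by translation. By~\eqref{eq:cost}, whenever
$y\in Kx\setminus\{x\}$ and $Z$ contains the predecessors of $y$ in $Kx$,
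\begin{equation}
 k(y|Z)\le8\xi(y|Z).
\label{eq:rest}
\end{equation}
Exposing $\mathcal R$ first and then the rest of each coset shows that
\begin{equation}
 \dim J(\mathcal R)\le8\Sigma.
\label{eq:transversal}
\end{equation}
For $Z$ disjoint from $Kx$, let $\xi(Kx|Z)$ be the total cost of exposing $Kx$
after $Z$, and put
\[
 L_x(Z)=(\Id-\Pi_{\{x\}})(\Pi_{Z\cup Kx}-\Pi_Z)(\Id-\Pi_{\{x\}}).
\]
This operator is positive semidefinite. Lemma~\ref{lem:cost}(ii) for $x$,
and~\eqref{eq:rest} for the other points of the coset, give
\begin{equation}
 \Tr L_x(Z)\le8\xi(Kx|Z).
\label{eq:leak}
\end{equation}

\emph{Step 2: distinct cosets are nearly independent.} Let $Z_q$ contain each
right coset independently with probability $q$. Put
$F_y=f_{Z_q\setminus Ky}(y)$ and $\mu(q)=\E F_y$. The law of $F_y$ does not
depend on $y$. The function $\mu$ is a nondecreasing polynomial on $[0,1]$ with
$\mu(0)=0$. We claim that
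\begin{equation}
 \mu(1/2)\le C\Sigma/k.
\label{eq:mu}
\end{equation}

Set $\Phi(q)=\E\rk(Z_q)/k=q+(1-q)\mu(q)$. Then
\begin{equation}
 k\Phi'(q)=\sum_{x\in\mathcal R}
 \E\bigl[\rk(Z_q\cup Kx)-\rk(Z_q\setminus Kx)\bigr]
\label{eq:derivative}
\end{equation}
is nonincreasing in $q$, so $\Phi$ is concave. Since $\Phi(0)=0$, the function
$(1-q)\mu(q)/q$ is nonincreasing. Equivalently, $q(1-q)\mu'\le\mu$.

For $x\in\mathcal R$ and $y\notin Kx$, let $Z=Z_q\setminus(Kx\cup Ky)$ and
$D_{x,y}=f_{Z\cup Kx}(y)-f_Z(y)$. Then
\[
 uD_{x,y}=\bigl\|A_y^{1/2}(\Pi_{Z\cup Kx}-\Pi_Z)\bigr\|_{\HS}^2.
\]
Insert $\Pi_{\{x\}}+(\Id-\Pi_{\{x\}})$ between the two factors to obtain
\[
 D_{x,y}\le2f_{\{x\}}(y)+\frac2u\Tr(A_yL_x(Z)).
\]
As $Kx$ is closed, $f_{\{x\}}(y)\le1/8$. Since also $0\le D_{x,y}\le1$,
\[
 \E D_{x,y}^2\le\frac14\E D_{x,y}
 +\frac2{u(1-q)}\E\Tr\bigl(A_yL_x(Z_q\setminus Kx)\bigr).
\]
Here we used that $Z$ has the law of $Z_q\setminus Kx$ conditioned on omitting
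$Ky$, an event of probability $1-q$. The Efron--Stein
inequality~\cite[Theorem~3.1]{BLM} states that
$\Var F_y\le q(1-q)\sum_x\E D_{x,y}^2$, and we have $\sum_x\E D_{x,y}=\mu'$.
Average over $y\in G$, using $\sum_yA_y=\Id$ and~\eqref{eq:leak}. This gives
\[
 \Var F_y\le\frac\mu4+\frac{16q}k\,\Xi(q),\qquad
 \Xi(q)=\sum_{x\in\mathcal R}\E\,\xi(Kx\,|\,Z_q\setminus Kx).
\]
For $q\le1/2$, Lemma~\ref{lem:cost}(i) applied to $Z_q$ gives
$\E F_y(1-F_y)\le4\Sigma/k$. Since $\Var F_y=\mu(1-\mu)-\E F_y(1-F_y)$, we
conclude that
\begin{equation}
 \mu(q)\left(\frac34-\mu(q)\right)\le\frac{4\Sigma+16q\,\Xi(q)}k.
\label{eq:quadratic}
\end{equation}

Ordering the cosets by independent uniform arrival times shows that
$\int_0^1\Xi\le\Sigma$. Let $q_0\in(0,1/2]$ be maximal with $\mu(q_0)\le1/2$,
and choose $q\in[q_0/2,q_0]$ with $q\,\Xi(q)\le2\Sigma$. The two monotonicity
properties above give $\mu(q_0)/4\le\mu(q)\le1/2$.
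Thus~\eqref{eq:quadratic} implies $\mu(q_0)\le576\Sigma/k$. Since
$\mu(q_0)=\min(\mu(1/2),1/2)\ge\mu(1/2)/2$, this proves~\eqref{eq:mu}.

\emph{Step 3: a nearby split space.} From now on write $\mu=\mu(1/2)$.
Concavity, $\Phi(1/2)=(1+\mu)/2$, and $\Phi(1)=1$ give
\[
 \Phi'(1/2)\le1+\mu,\qquad \Phi'(3/4)\ge4\bigl(1-\Phi(3/4)\bigr)\ge1-3\mu.
\]
Let $Y_x(Z)$ be the space of restrictions to $Kx$ of functions in
$J(Z\setminus Kx)$. It decreases as $Z$ grows, and
$\sum_x\E\dim Y_x(Z_q)=k\Phi'(q)$ by~\eqref{eq:derivative}. Take independent
copies $Z,Z'$ of $Z_{1/2}$, so that $Z\cup Z'$ has the law of $Z_{3/4}$. The
space $V=\bigoplus_xY_x(Z')$ is $K$-split, with $\E\dim V\le(1+\mu)k$.

We have $J(Z)\subset\bigoplus_xY_x(Z)$ and
$Y_x(Z\cup Z')\subset Y_x(Z)\cap Y_x(Z')$. Hence the expected codimension of
$J(Z)\cap V$ in $J(Z)$ is at most $k\Phi'(1/2)-k\Phi'(3/4)\le4\mu k$. The same
holds with $G\setminus Z$ in place of $Z$. The spaces $J(Z)$ and
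$J(G\setminus Z)$ meet trivially, and each has expected dimension
$(1-\mu)k/2$. Therefore $\E\dim(J\cap V)\ge(1-9\mu)k$, and
\[
 \E\dist(J,V)\le19\mu k\le C\Sigma.
\]

\emph{Step 4: invariance.} The $K$-split spaces are closed under sums,
intersections, and right translations. The formula
$\dist(J,V)=k+\dim V-2\dim(J\cap V)$ shows that
\[
 \dist(J,V+V')+\dist(J,V\cap V')\le\dist(J,V)+\dist(J,V').
\]
So the sum of two $K$-split spaces nearest to $J$ is again nearest to $J$. Let
$J^*$ be the largest such space. Being unique, it is right-invariant, and
Step~3 gives $\dist(J,J^*)\le C\Sigma$. Finally, by invariance
and~\eqref{eq:transversal},
\[
 [G:K]\,\kappa=\dim J^*(\mathcal R)\le\dim J(\mathcal R)+\dist(J,J^*)
 \le C\Sigma.\qedhere
\]
\end{proof}

The use of a largest minimizer in Step~4, and again in
Lemma~\ref{lem:divisibility}, is borrowed from the theory of canonical
filtrations of lattices; see~\cite{Grayson}.

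\section{Verifying the height inequality}\label{sec:verify}

We return to the groups of Section~\ref{sec:setup}, with $t$ large.

\subsection{Supports in one affine factor}

Fix $i$, and drop the subscript from $p_i,\ell_i,T_i,H_i$. Let
$J\subset U^{G_i}$ be nonzero and right-invariant, with $u=\dim J/(p\ell)$ and
slack $\Sigma$. Its right $H$-invariant elements form the space
\begin{equation}
 W=\{w\in U^{\F_p}:\text{the function }g\mapsto w(g0)\text{ lies in }J\}.
\label{eq:W}
\end{equation}
Write $J^\circ=(1-e_i)J$ and $W^\circ=(1-e_i)W$, and put $k_0=\dim e_iW$ and
$k_1=\dim e_iJ$. Thus $W^\circ$ consists of the functions in $W$ with sum zero,
and $e_iW$ of the constant ones. Since $H$ permutes the nontrivial characters
of $T$ freely,
\begin{equation}
 \dim W^\circ=\frac{\dim J^\circ}\ell=pu-\frac{k_1}\ell.
\label{eq:dimW}
\end{equation}

\begin{lemma}[Support bounds]\label{lem:support}
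There is an absolute constant $C_1\ge1$ such that every $Z\subset\F_p$
satisfies
\begin{itemize}
\item[(i)] $\dim W_Z\le(p/j)\,u|Z|$;
\item[(ii)] $\dim W_Z\le u|Z|+k_0+C_1\Sigma/\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) If $Z=\F_p$, use $\dim W\le\dim J=p\ell u$. If $j\le|Z|<p$, then $W_Z$
contains no nonzero constant, so $\dim W_Z\le\dim W^\circ\le pu$.

Suppose that $0<|Z|<j$. For each of the $j$ orbits $O$ of $H$ on
$\F_p^\times$, let $\Pi_O$ be the Fourier projection onto the frequencies in
$O$. It commutes with $G_i$, so it is given by a right convolution and
preserves $W\otimes\C$. Its diagonal entries are $\ell/p$. Its other entries
have modulus at most $p^{-1/2}$, because the sum
$\sum_{a\in O}\exp(2\pi\sqrt{-1}\,ax/p)$ is $H$-invariant in $x$ and has
squared $\ell^2$ norm $p\ell$. For large $p$, the $Z\times Z$ submatrix of
$\Pi_O$ is therefore strictly diagonally dominant, so $\Pi_O$ is injective on
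$W_Z\otimes\C$. Summing over $O$ gives $j\dim W_Z\le\dim W^\circ\le pu$.

(ii) Take $K,J^*,\kappa$ from Proposition~\ref{prop:structure}. Define $u^*$
and $W^{*\circ}$ from $J^*$ as above, and let $V=(W^{*\circ})_Z$. The first
equality in~\eqref{eq:dimW}, applied to $J+J^*$ and $J\cap J^*$, gives
$\dist(W^\circ,W^{*\circ})\le C\Sigma/\ell$. Hence
$\dim W_Z\le k_0+\dim V+C\Sigma/\ell$. Also $p|u-u^*|\le C\Sigma/\ell$. It
suffices to prove
\begin{equation}
 \dim V\le u^*|Z|+[G_i:K]\,\kappa/\ell.
\label{eq:model-support}
\end{equation}
For $w\in V$ and $x\in\F_p$, the function $w_x(g)=w(gx)$ on $K$ belongs to
$J^*_K$, since $J^*$ is right-invariant and $K$-split.

First suppose that $K\cap T=1$. Then $K$ is cyclic, fixes some point $x_0$, and
acts freely on the other points. Let $x$ run over representatives of these
other orbits. Since $w$ has sum zero, it is determined by the $w_x$. Each $w_x$
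is supported on a set $Z_x\subset K$ of size $|Z\cap Kx|$. The form
$\sum_{g\in Z_x}|F(g)|^2$ on $J^*$ has trace $u^*|Z_x|$ and equals $|F|^2$ on
$J^*_{Z_x}$, so $\dim J^*_{Z_x}\le u^*|Z_x|$. Summing gives
$\dim V\le u^*|Z|$.

Otherwise $T\subset K$. Let $Z^c=\F_p\setminus Z$, and consider the map
\[
 V^{Z^c}\to J^*_K,\qquad
 (w^{(x)})_{x\in Z^c}\longmapsto
 \Bigl(g\mapsto\sum_{x\in Z^c}w^{(x)}(gx)\Bigr).
\]
Every function in its image vanishes at $1$, so its rank is at most $\kappa$.
As $K$ is transitive, its squared Hilbert--Schmidt norm is
$(|K|/p)|Z^c|\dim V$. Its squared operator norm is at most $p$, because
\[
 \sum_{\alpha,\beta\in\F_p}\Bigl|\sum_xw^{(x)}(\alpha x+\beta)\Bigr|^2
 =p\sum_x|w^{(x)}|^2.
\]
Here the cross terms vanish since each $w^{(x)}$ has sum zero. Comparing the
two norms gives
\[
 \frac{|Z^c|}p\dim V\le\frac{p\kappa}{|K|}=\frac{[G_i:K]\,\kappa}\ell.
\]
Moreover $(|Z|/p)\dim V\le u^*|Z|$, by~\eqref{eq:dimW} for $J^*$. Adding these
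inequalities proves~\eqref{eq:model-support}.
\end{proof}

\subsection{Passing to the product}

\begin{proposition}[Product height bound]\label{prop:product}
Take $c_0=1/(2C_1)$. If $V\subset\Q^X$ has dimension $v$ and is preserved by
every $G$-equivariant endomorphism of $\Q^X$, then
\[
 h(V)\ge v\log\frac{|X|}v-a(V)\log\frac Pj.
\]
\end{proposition}

\begin{proof}
We prove the corresponding statement for $X_1\times\dots\times X_i$ by
induction on $i$. For $i=0$ it is trivial. For the inductive step, let
$U=\Q^{X_1\times\dots\times X_{i-1}}$, $m=\dim U$, and $b=b_i$, and regard
$V\ne0$ as a subspace of $U^{X_i}$.

The following maps are equivariant: the projections onto the orbits in $X_i$,
right translations on $G_i$, pullback along $g\mapsto g0$, and the adjoint of
that pullback. It follows that $V=J\oplus W^{\oplus b}$, where $J$ is
right-invariant and $W$ is given by~\eqref{eq:W}. In particular,
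$h(V)=h(J)+b\,h(W)$.

For either $J$ or $W$, and any ordering, the spaces $U_x$ of
Lemma~\ref{lem:chain} are preserved by the equivariant endomorphisms of $U$.
The induction hypothesis gives
\[
 h(U_x)\ge k_x\log\frac m{k_x}-\lambda(U_x),\qquad\text{where }
 \lambda(Y)=\log\frac Pj\sum_{i'<i}\dim e_{i'}Y.
\]
The quantity $\lambda$ is additive along the filtration. An ordering of $G_i$
of maximal cost therefore yields
\begin{equation}
 h(J)+\lambda(J)\ge(\dim J)\log(m/u)+\Sigma.
\label{eq:hJ}
\end{equation}
Similarly, every ordering of $\F_p$ yields
$h(W)+\lambda(W)\ge\sum_xk_x\log(m/\Tr A_x)$, where $A_x$ now refers to $W$ and
terms with $k_x=0$ are omitted. This remains true if $(k_x)$ is replaced by any
point $(z_x)$ in the convex hull of these vectors. Since
$\sum z_x=\dim W=\sum\Tr A_x$, the log-sum inequality gives
\begin{equation}
 h(W)+\lambda(W)\ge\sum_xz_x\log(m/z_x).
\label{eq:hW}
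\end{equation}

Following Fujishige~\cite{Fujishige}, choose $z$ of minimal Euclidean norm. We
claim that each level set $Z=\{x:z_x>y\}$, with $y\ge0$, satisfies
\begin{equation}
 \sum_{x\in Z}z_x=\dim W_Z.
\label{eq:level}
\end{equation}
Indeed, for every ordering and every $Z$ we have
$\sum_{x\notin Z}k_x\le\rk(\F_p\setminus Z)$. Thus
$\sum_{x\in Z}k_x\ge\dim W_Z$, with equality if $Z$ is a final segment. Let
$(k_x)$ come from an ordering in which $z_x$ is nondecreasing. By minimality,
\[
 0\le\sum_xz_x(k_x-z_x)=\int_0^\infty\sum_{x:z_x>y}(k_x-z_x)\,dy.
\]
The integrand is a nonpositive, right-continuous step function, so it
vanishes. This proves~\eqref{eq:level}.

Apply Lemma~\ref{lem:support}(i) to the set where $z$ is largest, and
Lemma~\ref{lem:support}(ii) to $\{z>u\}$. Together with
$\sum_x(u-z_x)=k_1/\ell-k_0$, which follows from~\eqref{eq:dimW}, we obtain
\[
 \max_xz_x\le\frac Pj\,u,\qquad
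 \sum_x(z_x-u)_+\le k_0+\frac{C_1\Sigma}\ell,\qquad
 \sum_x(u-z_x)_+\le\frac{k_1+C_1\Sigma}\ell.
\]
Let $\psi(y)=y\log(y/u)-y+u$. Then $\psi(y)\le u-y$ on $[0,u]$, and
$\psi(y)\le(y-u)\log(P/j)$ on $[u,Pu/j]$. Since $b\le c_0\ell/\log P$,
\begin{equation}
 b\sum_x\psi(z_x)\le(bk_0+k_1)\log\frac Pj+2c_0C_1\Sigma
 =(\dim e_iV)\log\frac Pj+\Sigma.
\label{eq:psi}
\end{equation}
Finally, $\log y\le y-1$ gives
\[
 v\log\frac{m|X_i|}v\le v\log\frac mu+u|X_i|-v
 =v\log\frac mu+b\sum_x(u-z_x).
\]
Combining this with~\eqref{eq:hJ} and~\eqref{eq:hW}, we get
\[
 h(V)+\lambda(V)\ge v\log\frac{m|X_i|}v+\Sigma-b\sum_x\psi(z_x).
\]
Now~\eqref{eq:psi} completes the induction.
\end{proof}

\subsection{Obtaining a strict inequality}

Ideals of very small codimension will be treated by duality, using the next
lemma.

\begin{lemma}[Divisibility bound]\label{lem:divisibility}
If $W\subset\Q^\Omega$ is preserved by every $e_i$, then
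\[
 h(W)\ge\sum_i\left(\dim e_iW-\frac{\dim W}{p_i}\right)\log p_i.
\]
\end{lemma}

\begin{proof}
The left side minus the right side attains a minimum over such $W$, because
$e^{h(W)}$ is a positive integer. By~\eqref{eq:height-facts}, a sum of
minimizers is a minimizer. The largest minimizer is $G$-invariant, so we may
assume that $W$ is $G$-invariant.

Fix $i$ and write $p=p_i$. Let $L=W\cap\Z^\Omega$, and let $\tau$ generate
$T_i$. On $L/pL$, the operator $pe_i=1+\tau+\dots+\tau^{p-1}$ equals
$(\tau-1)^{p-1}$, and $(\tau-1)^p=0$. Its rank counts Jordan blocks of size
$p$, so its kernel has codimension at most $(\dim W)/p$.

Since $T_i$ acts freely on $\Omega$, each $x\in L\cap e_iW$ equals $pe_ix'$ for
some $x'\in\Z^\Omega$. Then $\langle x,y\rangle=\langle x',pe_iy\rangle$, so
$x$ is orthogonal modulo $p$ to that kernel. These $x$ span a subspace of
$L/pL$ of dimension $\dim e_iW$. Hence the Gram matrix of $L$ has nullity at
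least $\dim e_iW-(\dim W)/p$ modulo $p$, and the $p$-adic valuation of its
determinant is at least this large. The primes $p_i$ are distinct, so the
lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Fix a right ideal $I\ne0,\Q G$. For $Y\in\{X,G,\Omega\}$, let
$\rho_Y,h_Y,a_Y$ be the values of $\dim,h,a$ at $I\Q^Y$, divided by $|Y|$. Each
quantity for $\Omega$ is the mean of those for $X$ and $G$. Put
\[
 \rho=\rho_\Omega,\qquad \phi(y)=y\log(1/y),\qquad \eta=\frac{t\log P}P,
\]
and note that $\varpi\log P\le2\eta$. We shall prove
\begin{equation}
 \Psi:=h_\Omega+(a_\Omega-\varpi\rho)\log s-\phi(\rho)
 \ge\eta\min(\rho,1-\rho).
\label{eq:goal}
\end{equation}
Since $1/n\le\rho\le1-1/n$ and $\eta\ge1/n$, this gives $n\Psi\ge1/n$. By
\eqref{eq:rescale}, that is~\eqref{eq:stable}.

Let $e^\circ=\prod_i(1-e_i)$. The $G_i$-module $(1-e_i)\Q G_i$ is the sum of
$\ell_i$ copies of $(1-e_i)\Q^{\F_{p_i}}$, as one sees from their characters.
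So the character of $e^\circ\Q^Y$, divided by $|Y|$, is the same for all three
choices of $Y$. Consequently $\rho^\circ=\dim(e^\circ I\Q^Y)/|Y|$ does not
depend on $Y$, and
\begin{equation}
 \rho^\circ\le\rho_Y\le\rho^\circ+a_Y.
\label{eq:top}
\end{equation}
Using $\log y\le y-1$, we deduce that
\[
 \phi(\rho)-\frac{\phi(\rho_X)+\phi(\rho_G)}2
 \le\frac{(\rho_X-\rho)^2}\rho\le\frac{|\rho_X-\rho_G|}2\le a_\Omega.
\]
View $I$ as a right-invariant subspace of $\Q^G$, with slack $\Sigma$.
Lemma~\ref{lem:chain} with $m=1$ gives
\begin{equation}
 h_G\ge\phi(\rho_G)+\Sigma/|G|.
\label{eq:regular}
\end{equation}
Combine these estimates with Proposition~\ref{prop:product} and
$\log s-\log(P/j)\ge20$. The result is
\[
 \Psi\ge19a_\Omega+\frac\Sigma{2|G|}-2\eta\rho.
\]
We may therefore assume that $a_\Omega\le\eta\rho$ and
$\Sigma\le6\eta\rho|G|$. In particular, $\rho_X$ and $\rho_G$ are both
$(1+O(\eta))\rho$.

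Apply Proposition~\ref{prop:structure} to $I$, obtaining $K$ and $I^*$ with
$\dist(I,I^*)=O(\eta\dim I)$ and $\kappa=O(\eta\dim I^*_K)$. The functions are
scalar, so $\kappa\ge\dim I^*_K-1$. This forces $\dim I^*_K=1$. A
one-dimensional rational representation of a group of odd order is trivial.
Thus $I^*=e_K\Q G$, where $e_K$ is the average over $K$, and
\[
 \rho=(1+O(\eta))/|K|.
\]
Since the orders $|G_i|$ are coprime, $K=\prod_iK_i$ with $K_i\le G_i$. If
$T_i\subset K_i$, then $I\cap I^*\subset e_iI$, contradicting
$a_\Omega\le\eta\rho$. So $K_i\cap T_i=1$ for every $i$.

\emph{Case 1: $K\ne1$.} Put $V=I\Q^X$, $V^*=e^\circ e_K\Q^X$, and $v=|X|/|K|$.
The proportionality of characters, applied to $I+I^*$ and $I\cap I^*$, gives
\[
 \dist(V,V^*)\le a_X|X|+\frac{|X|}{|G|}\dist(I,I^*)=O(\eta v).
\]
We have $V^*=\bigotimes_iV_i^*$, where $V_i^*$ consists of the $K_i$-invariant
functions on $X_i$ with sum zero on each $T_i$-orbit. The dimension of $V_i^*$
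is $(1-1/p_i)|X_i|/|K_i|$.

Let $X'=\prod_iX_i'$ be the set of points with trivial stabilizer in $K$. If
$K_i\ne1$, then $X_i'$ omits exactly one point from each copy of $\F_{p_i}$. By
the sum-zero condition, restriction to $X_i'$ is injective on $V_i^*$. Hence
restriction to $X'$ is injective on $V^*$. At each omitted point, the
projection onto $V_i^*$ has diagonal entry $1-1/p_i$. The omitted points thus
carry a fraction $b_i|K_i|/|X_i|$ of its trace. Fix one $i$ with $K_i\ne1$. As
$|K_i|$ divides $\ell_i$, Lemma~\ref{lem:primes} shows that this fraction is
\[
 \gamma=\frac{\theta_i|K_i|}{p_i}\ge\frac{ct^3}{P\log P}.
\]
Also $\gamma\le1/2$. Comparing $V$ with $V^*$, we see that the orthogonal
projection $\Pi$ onto $V$ satisfies
\[
 \sum_{x\in X'}\Pi(x,x)\le(1-\gamma)\dim V^*+\dist(V,V^*)
 \le(1-\gamma+O(\eta))v.
\]

Choose $Z\subset X'$ whose evaluations form a basis of the dual of
$V\cap V^*$. Then $|Z|=(1-O(\eta))v$. Functions in $V^*$ are $K$-invariant, so
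every translate $gZ$, $g\in K$, has the same property, and these translates are
disjoint. Average~\eqref{eq:hadamard} over them and apply Jensen's inequality:
\[
 h(V)\ge|Z|\log\frac{|K||Z|}{\sum_{x\in X'}\Pi(x,x)}
 \ge v\bigl(\log|K|+\gamma-O(\eta\log|G|)\bigr).
\]
Together with~\eqref{eq:regular}, this gives
$|K|\Psi\ge\gamma/2-O(\eta\log|G|)$. But
$\eta\log|G|=O(t^2(\log P)^2/P)=o(\gamma)$, so~\eqref{eq:goal} holds.

\emph{Case 2: $K=1$.} Mark the quantities attached to $I^\perp$ with a prime.
Then $\rho'=1-\rho=O(\eta)$, $a'_\Omega=\varpi-a_\Omega$, and
$h'_\Omega=h_\Omega$. Since $\phi(1-\rho')\le\rho'$,
\[
 \Psi\ge h'_\Omega-a'_\Omega\log s-\rho'.
\]
If $a'_\Omega\ge\rho'/10$, then Lemma~\ref{lem:divisibility} and
$\log(P/(2s))=29\log2>20$ give
\[
 \Psi\ge20a'_\Omega-2\eta\rho'-\rho'\ge\rho'/2.
\]
Otherwise~\eqref{eq:top} gives $0.9\rho'\le\rho'_G\le2\rho'\le P^{-1/2}$. By
\eqref{eq:regular} for $I^\perp$, we have
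$h'_\Omega\ge\phi(\rho'_G)/2\ge\rho'(\log P)/5$. Hence
$\Psi\ge\rho'((\log P)/10-1)$. In both cases~\eqref{eq:goal} follows.
\end{proof}

\section{Averaging over invariant sublattices}\label{sec:average}

From now on $G,\Omega,n,N$ are as in Theorem~\ref{thm:criterion}, and $S$ is an
operator witnessing stability. Note that $|G|\le n\le N^{1/20}$. Write
$N=rn+d$ with $0\le d<n$, and let
\[
 M=(\Z^\Omega)^r\oplus\Z^d,
\]
with $G$ acting trivially on $\Z^d$. Use the inner product defined by $S$ on
each copy of $\R^\Omega$, and the standard one on $\R^d$. Norms, inner
products, and volumes below refer to this Euclidean structure on $\R^N$. The
lattice $M$ has covolume one, and $G$ acts orthogonally with character
$\chi(g)=r\fix(g)+d\ge0$. Put
\[
 \Gamma=\sum_g\left(\frac{\chi(g)}N\right)^2\ge\Gamma(\Omega)\ge1,\qquad
 \varepsilon=\frac1{\log N},\qquad
 \beta(x)^2=\frac1{|G|}\sum_g\frac{\langle x,gx\rangle^2}{\|x\|^4}.
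\]
Call $x$ \emph{short} if $0<\|x\|\le1+N^{-1/3}$.

\subsection{The random lattice}

Choose a prime $q\in[e^{nN},2e^{nN}]$, and set $Q=q^{n/N}$, so that
$e^{n^2}\le Q\le2e^{n^2}$. Define $R$ by $R^N\vol(B_N)=q^n/100$. By Stirling's
formula,
\begin{equation}
 R=Q\sqrt{\frac N{2\pi e}}\;e^{O((\log N)/N)}.
\label{eq:R}
\end{equation}
Let $\mathcal H=\Hom_G(M,\Z^\Omega)$. Choose $f\in\mathcal H/q\mathcal H$
uniformly at random, and put
\[
 \Lambda=R^{-1}\{v\in M:f(v)\equiv0\pmod q\}.
\]
This lattice is $G$-invariant and has covolume at most $100\vol(B_N)$.

For $0\ne v\in M$, let $W_v\subset\Q^\Omega$ be the span of $\mathcal Hv$. The
annihilator of $v$ in $\Q G$ is $\Q G(1-e)$ for some idempotent $e\ne0$, and
semisimplicity gives $W_v=e\Q^\Omega\ne0$. Call $v$, and also $v/R$,
\emph{generic} if $W_v=\Q^\Omega$. In that case $e=1$, so the orbit of $v$ is
free. In every other case~\eqref{eq:stable} applies to $W_v$.

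The group $\mathcal H$ has a basis of matrices with entries $0$ and $1$. If
$\|v\|\le2R$, the images of $v$ under this basis have integer entries of size
at most $N^2Q$. The matrix with these images as columns has $n$ rows, so its
minors are at most $n!(N^2Q)^n\le e^{2n^3}<q$ in absolute value. Its rank is
therefore unchanged modulo $q$, and
\begin{equation}
 \Prob(v/R\in\Lambda)=q^{-\dim W_v}\qquad(0<\|v\|\le2R).
\label{eq:membership}
\end{equation}
The same bound on entries shows that at most $(3N^2Q)^{n^2}\le e^{2n^4}$
different spaces $W_v$ arise from such $v$.

\subsection{Nongeneric vectors}

\begin{lemma}[Nongeneric vectors are rare]\label{lem:nongeneric}
The expected number of short nongeneric vectors in $\Lambda$ is $o(1)$.
\end{lemma}

\begin{proof}
Fix one of the spaces $W$ just counted, of dimension $0<k<n$. Every $v$ with
$W_v=W$ lies in the lattice
\[
 L=(W\cap\Z^\Omega)^r\oplus\Z^d.
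\]
This lattice has covolume $e^{rh_S(W)/2}$, and its rank $m=rk+d$ satisfies
$kN/n\le m\le kN/n+n$. Let $\lambda$ be the maximum of $1$ and the last
successive minimum of $W\cap\Z^\Omega$. Then $\lambda\le nN^2Q$, and $L$ has
covering radius at most $N\lambda$ in its span. Comparing volumes of Voronoi
cells and using~\eqref{eq:membership}, we bound the contribution of $W$ by
\[
 Q^{-kN/n}\vol(B_m)\bigl((1+N^{-1/3})R+N\lambda\bigr)^me^{-rh_S(W)/2}.
\]
We have $\vol(B_m)\le(2\pi e/m)^{m/2}$, $Q^{m-kN/n}\le e^{2n^3}$, and
$(N/m)^{m/2}\le n^n(n/k)^{rk/2}$. By~\eqref{eq:R}, the contribution is thus at
most
\begin{equation}
 e^{O(N^{2/3})}\left(1+\frac{N\lambda}R\right)^N
 \exp\left(-\frac r2\Bigl(h_S(W)-k\log\frac nk\Bigr)\right).
\label{eq:contribution}
\end{equation}

If $\lambda\le\sqrt Q$, the middle factor is at most $2$. By~\eqref{eq:stable},
the last factor is at most $e^{-r/(2n)}\le\exp(-N^{9/10}/4)$.

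If $\lambda>\sqrt Q$, recall that all the successive minima are at least
$n^{-1/2}$. Minkowski's second theorem then gives $e^{h_S(W)}\ge Qn^{-2n}$, so
$h_S(W)\ge n^2/2$. Since $k\log(n/k)\le n$, the last factor
in~\eqref{eq:contribution} is at most $e^{-nN/10}$. The middle factor is
$e^{O(N\log N)}$, and $n\ge N^{1/50}$.

In both cases~\eqref{eq:contribution} is at most $\exp(-cN^{9/10})$. Summing
over at most $e^{2n^4}$ spaces $W$ finishes the proof.
\end{proof}

\subsection{Generic vectors}

\begin{proposition}[A suitable lattice]\label{prop:lattice}
There is a $G$-invariant lattice $\Lambda\subset\R^N$ of covolume at most
$100\vol(B_N)$ such that
\begin{itemize}
\item[(i)] every short $x\in\Lambda$ has a free orbit and satisfies
$\|x\|\ge1$;
\item[(ii)] every short $x\in\Lambda$ satisfies
$\beta(x)^2\le(1+\varepsilon)\Gamma/|G|$;
\item[(iii)] the sum of $\|x\|^{-(1+\varepsilon)N}$ over the short
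$x\in\Lambda$ is at most $1/\varepsilon$.
\end{itemize}
\end{proposition}

\begin{proof}
The lattice $M/R$ has a fundamental cell of diameter at most $N/R\le N^{-2}$.
By~\eqref{eq:membership}, every set $\mathcal A$ of short vectors satisfies
\begin{equation}
 \E\,\#\{\text{generic }x\in\Lambda\cap\mathcal A\}
 \le\frac{\vol(\mathcal A+N^{-2}B_N)}{100\vol(B_N)}.
\label{eq:mean}
\end{equation}
In particular, for $y\ge0$, the expected number of short generic vectors with
$\|x\|^N\le e^y$ is at most $e^y/50$. The case $y=0$ and
Lemma~\ref{lem:nongeneric} show that (i) fails with probability at most
$1/50+o(1)$.

The part of the sum in (iii) coming from generic vectors of norm at least one
has expectation at most
\[
 \frac1{50}\sum_{y=0}^\infty e^{y+1}e^{-(1+\varepsilon)y}
 \le\frac1{10\varepsilon}.
\]
It exceeds $1/\varepsilon$ with probability at most $1/10$.

On the unit sphere, $\omega\mapsto\langle\omega,g\omega\rangle$ is
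$2$-Lipschitz with mean $\chi(g)/N$. By L\'evy's concentration inequality, it
differs from its mean by more than $N^{-1/8}$ on a set of normalized measure at
most $Ce^{-cN^{3/4}}$. Let $\mathcal A$ consist of the short vectors of norm at
least one whose direction has deviation greater than $2N^{-1/8}$ for some $g$.
Then~\eqref{eq:mean} is at most $C|G|\exp(N^{2/3}-cN^{3/4})=o(1)$. Every other
short vector of norm at least one satisfies
\[
 \beta(x)^2\le\Gamma/|G|+4N^{-1/8}\le(1+\varepsilon)\Gamma/|G|.
\]
The total failure probability is at most $1/50+1/10+o(1)<1$.
\end{proof}

\section{Selecting an ellipsoid}\label{sec:select}

We use \v{S}id\'ak's inequality~\cite{Sidak}: if $(\zeta_a)$ is a finite
centered jointly Gaussian family and $y_a>0$, then
\[
 \Prob(|\zeta_a|\le y_a\text{ for all }a)\ge\prod_a\Prob(|\zeta_a|\le y_a).
\]

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Fix $\Lambda$ as in Proposition~\ref{prop:lattice}. Let $\mathcal Q$ be the
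space of self-adjoint operators commuting with $G$, with the Hilbert--Schmidt
inner product. Its dimension is
\[
 D=\frac1{2|G|}\sum_g\bigl(\chi(g)^2+\chi(g^2)\bigr)
 \ge\frac{\Gamma N^2}{2|G|}.
\]
Define $\sigma,\tau>0$ by
\[
 e^{\sigma^2/2}=\varepsilon^4\Gamma N^2,\qquad
 \tau=\frac{4\sigma^2|G|}{(1+\varepsilon)\Gamma N^2}.
\]
Then $\sigma^2\asymp\log N$ and $\tau\le N^{-19/10}$. Let $A$ be a centered
Gaussian element of $\mathcal Q$ with variance $\tau$ in every unit direction,
and write $A[x]=\langle Ax,x\rangle$. The projection of $x\otimes x$ onto
$\mathcal Q$ is $|G|^{-1}\sum_ggx\otimes gx$. It follows that $A[x]/\|x\|^2$
has variance $\tau\beta(x)^2$. This is always at most $\tau$, and is at most
$(2\sigma/N)^2$ for short $x\in\Lambda$.

Fix a $1/4$-net of the unit sphere with at most $9^N$ points. We impose the
conditions
\begin{align}
 |A[\omega]|&\le N^{-2/5}&&\text{for $\omega$ in the net},\label{eq:net}\\
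 |A[x]|&\le\|x\|^2-e^{-2/N}&&\text{for short $x\in\Lambda$}.\label{eq:slabs}
\end{align}
Each condition in~\eqref{eq:net} fails with probability at most
$2\exp(-N^{11/10}/2)$. The product of their success probabilities is therefore
at least $1/2$.

For a short $x\in\Lambda$, write $\|x\|^N=e^y$, so that $0\le y\le N^{2/3}$.
Then
\[
 1-e^{-2(y+1)/N}\ge2(1-\varepsilon)(y+1)/N.
\]
Thus~\eqref{eq:slabs} permits at least $z=(1-\varepsilon)(y+1)/\sigma$ standard
deviations. Its success probability $\pi_x$ satisfies $\pi_x\ge c/\sigma$ and
$1-\pi_x\le2e^{-z^2/2}$. Apply $z^2/2\ge zw-w^2/2$ with
$w=\sigma(1+\varepsilon)/(1-\varepsilon)$, for which $w^2=\sigma^2+O(1)$. This
gives
\[
 -\log\pi_x\le\frac{1-\pi_x}{\pi_x}
 \le C\sigma e^{\sigma^2/2}\|x\|^{-(1+\varepsilon)N}.
\]
Condition~\eqref{eq:slabs} is the same at all $|G|$ points of an orbit, so we
impose it once per orbit. By \v{S}id\'ak's inequality and
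Proposition~\ref{prop:lattice}(iii), all the conditions hold together with
probability at least
\[
 \frac12\exp\left(-\frac{C\sigma e^{\sigma^2/2}}{\varepsilon|G|}\right)
 \ge\frac12\exp(-C\sigma\varepsilon^3D).
\]
On the other hand, the lower-tail bound for a chi-squared variable gives
\[
 \Prob\bigl(\|A\|_{\HS}^2\le(1-\varepsilon)\tau D\bigr)
 \le\exp(-\varepsilon^2D/4).
\]
Since $\sigma\varepsilon\to0$ and $\varepsilon^2D\to\infty$, the second
probability is smaller than the first. Hence some $A\in\mathcal Q$
satisfies~\eqref{eq:net}, \eqref{eq:slabs}, and
\[
 \|A\|_{\HS}^2\ge(1-\varepsilon)\tau D\ge2\sigma^2-O(1).
\]
These properties are shared by $-A$, so we may assume that $\Tr A\le0$.

By~\eqref{eq:net}, $\|A\|_{\op}\le2N^{-2/5}$. Thus
\[
 E=\{x:\|x\|^2+A[x]<e^{-2/N}\}
\]
is an ellipsoid contained in $(1+N^{-1/3})B_N$. By~\eqref{eq:slabs}, it
contains no nonzero point of $\Lambda$. Expanding the logarithm at each
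eigenvalue of $A$ gives
\[
 \log\det(\Id+A)\le\Tr A-\frac{1-\varepsilon}2\|A\|_{\HS}^2
 \le-\sigma^2+O(1).
\]
Consequently
\[
 \vol(E)=e^{-1}\det(\Id+A)^{-1/2}\vol(B_N)
 \ge c\,\varepsilon^4\Gamma N^2\vol(B_N).
\]
The sets $x+E/2$, for $x\in\Lambda$, do not overlap, and a linear map turns
them into equal balls. As $\Lambda$ has covolume at most $100\vol(B_N)$, the
resulting lattice packing has density at least
$c\,\Gamma(\Omega)N^2(\log N)^{-4}\,2^{-N}$.
\end{proof}

\end{document}
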